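\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\def\demo{\noindent{\bf Proof. }}
\def\QED{\hfill$\Box$}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\begin{center}
{\large\bf Short fundamental and totally unimodular cycle bases}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We study the problems of finding a shortest fundamental cycle
basis and a shortest totally unimodular cycle basis of a graph with $n$
vertices. It is shown that there is a constant $c>0$ such that both are
NP-hard to approximate within a factor $c\log n$, even for unweighted
graphs of maximum degree five. This is optimal up to a factor
$O(\log\log n)$. The first problem was only known to be APX-hard, and
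the complexity of the second was open. As an application, the same bound
holds for spanning trees of minimum average stretch and for optimum
communication spanning trees.
\end{abstract}

\section{Introduction}

Let $G$ be a connected graph with $n$ vertices and $q$ edges, and let
$\nu=q-n+1$ be its cycle rank. Once the edges are oriented, each cycle of
$G$ gives a vector in $\{0,\pm1\}^q$, defined up to sign. A {\it cycle
basis\/} is a set of $\nu$ cycles whose vectors are linearly independent
over $\mathbb{Q}$, and its {\it length\/} is the sum of the lengths of its
cycles. A basis is {\it fundamental\/} if it consists of the cycles that
the edges outside a spanning tree close with that tree. It is {\it totally
unimodular\/} if the $\nu\times q$ matrix of its vectors is totally
unimodular. Fundamental bases are totally unimodular, because their
matrices are network matrices \cite[Chapter~19]{Schr}. Let ${\rm cb}(G)$,
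${\rm tu}(G)$ and ${\rm fb}(G)$ be the least length of an arbitrary, a
totally unimodular and a fundamental basis. Then
$$
{\rm cb}(G)\ \leq\ {\rm tu}(G)\ \leq\ {\rm fb}(G).
$$
Our purpose is to determine how well the last two numbers can be
approximated in polynomial time.

Shortest bases without restrictions can be found in polynomial time
\cite{horton,survey}. Computing ${\rm fb}(G)$ is NP-hard by a result of
Deo, Prabhu and Krishnamoorthy \cite{DPK}. Galbiati, Rizzi and Amaldi
\cite{GRA} proved that it is APX-hard, i.e., hard to approximate within
some fixed factor $1+\epsilon$. On the other side, the low stretch
spanning trees introduced by Alon, Karp, Peleg and West \cite{AKPW} give,
in the form due to Abraham and Neiman \cite{AN}, an approximation within
$O(\log n\log\log n)$. As far as we know, it was open whether a constant
factor can be achieved. For ${\rm tu}(G)$ not even NP-hardness was known;
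this question is left open by Liebchen and Rizzi \cite{LR} and in the
survey \cite{survey}. For other classes of bases, which are not treated
here, see \cite{rizzi,RL}.

We answer both questions at once. The main result
(Theorem~\ref{main}) says that, for some constant $c>0$, it is NP-hard to
distinguish between
$$
{\rm fb}(G)\leq L\qquad\mbox{and}\qquad{\rm tu}(G)>cL\log n .
$$

There is a parallel with the work of Gitler, Reyes and Villarreal
\cite{GRV}. They measure a distinguished family of cycles, the chordless
ones, against the cycle rank, and they exclude a configuration by turning
it into a linear relation over $\mathbb{Z}_2$ in the cycle space
\cite[Lemma~2.9 and Theorem~2.13]{GRV}. They also build a spanning tree
all of whose fundamental cycles have a prescribed shape
\cite[Theorem~4.16]{GRV}. Our argument has similar steps, with shortness in the place
of chordlessness. In Section~\ref{trees}, which contains the main
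construction, a formula is encoded in a weighted graph. If the formula is
satisfiable, we build a spanning tree whose fundamental cycles are short
on average. If it is not, such a tree would contain too many short paths
of a certain kind, and a linear relation among these paths gives a
contradiction (see Lemma~\ref{forest}).

In Section~\ref{unimodular} we pass from spanning trees to totally
unimodular bases. Seymour's decomposition theorem implies that a totally
unimodular basis of a $4$-connected triangle-free graph is a family of
paths in a tree obtained by splitting vertices (see
Proposition~\ref{split}). Replacing each vertex by a large torus makes
such splitting useless (see Theorem~\ref{transfer}). The main result and
its applications are in Section~\ref{bases}.

Some of the devices come from elsewhere. Large girth is used to force
large stretch in \cite{AKPW}. It is used in proofs of hardness by Andrews
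and Zhang \cite{AZ} for routing, and by Dinitz, Kortsarz and Raz
\cite{DKR} for spanners. Expanders are used to raise the girth of
constraint problems by Kun \cite{kun}. The argument with rows and columns
in Section~\ref{unimodular} is the usual one for the tree-width of grids.
We follow \cite{diestel} for graphs and \cite{oxley} for matroids.

\section{Stretch of spanning trees}\label{trees}

A {\it weighted graph\/} is a connected graph $G$ with at least one edge,
without loops but possibly with parallel edges, together with a positive
integer $w(e)$ for each edge $e$. Lengths of paths, cycles and bases are
then measured with $w$, and $w(G)$ is the sum of all the weights. If $T$
is a spanning tree, $d_T(x,y)$ is the length of the path of $T$ from $x$
to $y$, and $d_T(e)$ is this length for the two ends of $e$. We set
$$
\sigma(T)=\sum_{e\in E(G)}d_T(e),\qquad \sigma(G)=\min_T\sigma(T).
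$$
When all the weights are $1$, the number $\sigma(T)$ is the {\it total
stretch\/} of $T$.

Two known results will be needed. A 3CNF-5 {\it formula\/} is a formula
in conjunctive normal form in which each clause has three literals on
distinct variables and each variable occurs in five clauses.

\begin{Theorem}{\rm\cite[Section~2.1]{feige}}\label{pcp}
There is $\epsilon>0$ such that it is {\rm NP}-hard to distinguish the
satisfiable {\rm 3CNF-5} formulas from those in which no assignment
satisfies more than a fraction $1-\epsilon$ of the clauses.
\end{Theorem}

Formulas of the second kind will be called {\it far from satisfiable}.

\begin{Theorem}{\rm\cite{LPS}}\label{lps}
Let $p\equiv1\pmod 4$ be a prime. For each large enough prime
$\ell\equiv1\pmod{4p}$ one can construct, in time polynomial in $\ell$, a
subset $S=S^{-1}$ of $\Gamma={\rm PSL}_2(\mathbb{Z}/\ell\mathbb{Z})$ with
$p+1$ elements, none of order $1$ or $2$, with the following property. The
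Cayley graph of $(\Gamma,S)$ has girth at least $2\log_p\ell$, and its
adjacency operator has norm at most $2\sqrt p$ on the functions of mean
zero.
\end{Theorem}

\begin{Definition}\rm A {\it typed graph\/} is a graph $H$ in which the
edges at each vertex $v$ are partitioned into three sets $E(v,1)$,
$E(v,2)$, $E(v,3)$, possibly empty. A {\it labeling\/} assigns a label
$a(v)\in\{1,2,3\}$ to some of the vertices. An edge $e=\{u,v\}$ is {\it
active\/} if $u$ and $v$ are labeled and
$e\in E(u,a(u))\cap E(v,a(v))$.
\end{Definition}

\begin{Proposition}\label{girth}
There are constants $\delta>0$ and $\Delta$ with the following property.
From a {\rm 3CNF-5} formula with $m$ clauses, $m$ large, one can compute in
polynomial time an integer $\gamma\geq\max\{3,\delta\log m\}$, a simple
regular graph $X$ of degree between $6$ and $\Delta$ and girth greater than
$\gamma$, and a typed graph $H$ of maximum degree at most $\Delta$ and girth
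at least $\gamma$, such that\/{\rm :}
\begin{description}
\item{\rm (a)} If the formula is satisfiable, there is a labeling of all
the vertices of $H$ with no active edge.
\item{\rm (b)} If the formula is far from satisfiable, every labeling that
leaves at most $\delta|V(H)|$ vertices unlabeled has at least $|V(H)|$
active edges.
\end{description}
\end{Proposition}

\demo Fix a prime $p\equiv1\pmod4$ with
$(p-1)/36-2\sqrt p-2\geq2/\epsilon$. By the prime number theorem for
arithmetic progressions there is a prime $\ell\equiv1\pmod{4p}$ between $m$
and $2m$. Let $\Gamma$ and $S$ be as in Theorem~\ref{lps}, and let $X$ be
their Cayley graph. Set $N=|\Gamma|$ and
$\gamma=\lfloor(2\log_p\ell)/45\rfloor$. Pick $\alpha\in S$ and set
$S_0=S\setminus\{\alpha,\alpha^{-1}\}$. The adjacency operator of $S_0$ has
norm at most $2\sqrt p+2$ on the functions of mean zero. Hence, if
$A,B\subset\Gamma$ have at least $N/6$ elements each, then
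\begin{equation}\label{mixing}
|\{(g,s)\in A\times S_0\,\vert\, gs\in B\}|\ \geq\
(p-1)\frac{|A||B|}{N}-(2\sqrt p+2)N\ \geq\ \frac{2N}{\epsilon}.
\end{equation}

A {\it conflict\/} is a quadruple $(i,a,j,b)$, with $i<j$, such that the
$a$th literal of clause $i$ is the negation of the $b$th literal of clause
$j$. Each clause takes part in at most $12$ conflicts. So we can color the
conflicts greedily with colors $0,\ldots,22$ in such a way that two
conflicts with a common clause have different colors. The vertices of $H$
are the pairs $(i,g)$, where $i$ is a clause and $g\in\Gamma$. For each
conflict $(i,a,j,b)$ of color $c$, each $g\in\Gamma$ and each $s\in S_0$,
we put an edge between
$$
u=(i,g)\quad\mbox{and}\quad v=(j,\,g\alpha^cs\alpha^{-c}),
$$
and we place it in $E(u,a)$ and in $E(v,b)$. The degrees of $H$ are at
most $\Delta=12(p-1)$.

Consider a cycle of $H$ of length $k$. Its $t$th step multiplies the
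second coordinate on the right by $\alpha^{c_t}s_t\alpha^{-c_t}$, where
$c_t$ is a color and $s_t\in S_0$. Thus
$$
\alpha^{c_1}s_1\,\alpha^{c_2-c_1}s_2\cdots
\alpha^{c_k-c_{k-1}}s_k\,\alpha^{-c_k}=1 .
$$
If $c_t=c_{t+1}$, the two steps come from the same conflict. In that case
$s_{t+1}\neq s_t^{-1}$, for otherwise they would use the same edge.
Therefore the left side is a nonempty reduced word in $S$, of length at
most $k+22(k+1)\leq45k$. It gives a closed walk of $X$ without
backtracking, so $45k\geq2\log_p\ell$ and $k\geq\gamma$.

To prove (a), choose a true literal in each clause $i$ and use its
position as the label of all the vertices $(i,g)$.

To prove (b), take $\delta\leq\epsilon/4$ small enough to have
$\gamma\geq\delta\log m$. Call a clause $i$ {\it good\/} if at least $N/2$
of the vertices $(i,g)$ are labeled. There are at least $(1-\epsilon/2)m$
good clauses. For each of them choose a label $a_i$ that is used at least
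$N/6$ times on the vertices $(i,g)$. Let $r$ be the number of conflicts
$(i,a_i,j,a_j)$ between good clauses. If one clause is discarded from each
of these conflicts, the remaining good clauses can be satisfied
simultaneously. Hence $(1-\epsilon/2)m-r\leq(1-\epsilon)m$, that is,
$r\geq\epsilon m/2$. Take one of these conflicts, of color $c$, and let
$A$ and $B$ be the sets of $g\in\Gamma$ such that $(i,g)$ has label $a_i$,
respectively $(j,g)$ has label $a_j$. By (\ref{mixing}), applied to
$A\alpha^c$ and $B\alpha^c$, this conflict gives at least $2N/\epsilon$
active edges. In all there are at least $mN=|V(H)|$ active edges. \QED

\subsection*{A weighted graph with hubs}

Let $\gamma$, $X$ and $H$ be as in Proposition~\ref{girth}, and set
$N=|V(X)|$. Let $H'$ be the graph obtained by subdividing each edge $e$ of
$H$ with a new vertex $z_e$. Its girth is at least $2\gamma$. A {\it
cell\/} at a vertex $v$ of $H$ is a quadruple
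$$
\xi=(v;e_1,e_2,e_3),\qquad e_a\in E(v,a)\ \mbox{ for }a=1,2,3.
$$
There are at most $\Delta^3$ cells at $v$.

We define a weighted graph $G$. Its vertices are the vertices of $H'$, one
further vertex $o$ and, for each cell $\xi$, the vertices of a copy $X_\xi$
of $X$ and three {\it hubs\/} $h_{\xi,1},h_{\xi,2},h_{\xi,3}$. The edges
of $H'$ are not edges of $G$. For each cell $\xi=(v;e_1,e_2,e_3)$ the
graph $G$ has the edges in the first four rows of the following table, and
it also has those in the last row. The multiplicity is the number of
parallel edges between each pair of ends.

\begin{center}
\begin{tabular}{l|l|c|c}
name & ends & weight & multiplicity\\ \hline
inner edges & two adjacent vertices of $X_\xi$ & $1$ & $\gamma^2$\\
hub edges & $h_{\xi,a}$ and a vertex of $X_\xi$ \ $(a=1,2,3)$ & $1$ & $1$\\
spokes & $v$ and a vertex of $X_\xi$ & $\gamma$ & $\gamma$\\
cables & $h_{\xi,a}$ and $z_{e_a}$ \ $(a=1,2,3)$ & $\gamma$ & $\gamma N$\\
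outer edges & $o$ and a vertex of $H'$ & $\gamma^2$ & $1$
\end{tabular}
\end{center}

Informally, the inner edges force a good tree to use a hub of each cell.
The spokes and the cables then force it to contain a short path from $v$
to one of $z_{e_1},z_{e_2},z_{e_3}$.

\begin{Lemma}\label{yes}
If $H$ has a labeling of all its vertices with no active edge, then
$w(G)+\sigma(G)\leq C\gamma^2N|V(H)|$, where $C$ depends only on $\Delta$.
\end{Lemma}

\demo The table gives $w(G)=O(\gamma^2N|V(H)|)$. We say that a cell
$\xi=(v;e_1,e_2,e_3)$ {\it selects\/} the edge $e_{a(v)}$. A spanning tree
$T$ is built in three steps.

First take one cable at each hub and, for each cell $\xi$ at each vertex
$v$, all the hub edges at $h_{\xi,a(v)}$. This gives a forest. Its
components are the isolated vertices $o$ and $v\in V(H)$, and one tree
$T_e$ containing $z_e$ for each edge $e$ of $H$. The vertices of $T_e$ are
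within distance $\gamma+1$ of $z_e$, and $X_\xi$ lies in $T_e$ when $\xi$
selects $e$.

Next, for each selected edge $e$, choose one cell that selects $e$ and add
one spoke of that cell. Since $e$ is not active, all the cells that select
$e$ are at the same end $v$ of $e$. The new spoke joins $T_e$ to $v$, and
$d_T(v,z_e)=2\gamma+1$.

Finally add the outer edges at the vertices of $H$ and at the vertices
$z_e$ with $e$ not selected. The result is a spanning tree $T$.

We have $d_T(f)=2$ for an inner edge $f$, $d_T(f)\leq3\gamma+2$ for a
spoke, and $d_T(f)=\gamma$ for a cable. Every vertex is within distance
$\gamma^2+3\gamma+2$ of $o$, so $d_T(f)\leq5\gamma^2$ for the hub edges and
the outer edges. Multiplying by the numbers of edges of each kind, we get
$\sigma(T)=O(\gamma^2N|V(H)|)$. \QED

\medskip

In the next two lemmas $T$ is any spanning tree of $G$. An edge
$\{v,z_e\}$ of $H'$ is called {\it short\/} if $d_T(v,z_e)<\gamma^2$.

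\begin{Lemma}\label{forest}
The short edges form a forest in $H'$.
\end{Lemma}

\demo We use chains with coefficients in $\mathbb{Z}_2$. Define a linear
map $\varphi$ from the chains of $G\setminus\{o\}$ to the chains of $H'$ as
follows. It fixes the vertices of $H'$. If $\xi=(v;e_1,e_2,e_3)$ is a cell,
$\varphi$ sends the hubs of $\xi$ and the vertices of $X_\xi$ to $v$, and
it sends each cable at $h_{\xi,a}$ to the edge $\{v,z_{e_a}\}$. All the
other edges go to $0$. This map commutes with the boundary operator.

Let $f=\{v,z_e\}$ be short and let $P_f$ be the path of $T$ from $v$ to
$z_e$. This path has no outer edge and fewer than $\gamma$ cables. Hence
$\varphi(P_f)+f$ is an element of the cycle space of $H'$ with at most
$\gamma$ edges. As $H'$ has girth at least $2\gamma$, we get
$\varphi(P_f)=f$.

Suppose that the short edges $f_1,\ldots,f_k$ form a cycle. Then
$P_{f_1}+\cdots+P_{f_k}$ has boundary zero and is supported on the tree
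$T$, so it is zero. Applying $\varphi$ gives $f_1+\cdots+f_k=0$, which is
absurd. \QED

\medskip

For a cell $\xi$, let $\sigma_\xi$ be the sum of $d_T(f)$ over the inner
edges, spokes and cables $f$ of $\xi$.

\begin{Lemma}\label{cell}
Let $\xi=(v;e_1,e_2,e_3)$ be a cell. If $\sigma_\xi<\gamma^3N/12$, then
$\{v,z_{e_a}\}$ is short for some $a$.
\end{Lemma}

\demo From the multiplicities of the cables, the spokes and the inner
edges we obtain, in this order:
\begin{description}
\item{\rm (i)} $d_T(h_{\xi,a},z_{e_a})<\gamma^2/12$ for $a=1,2,3$.
\item{\rm (ii)} Fewer than $N/4$ vertices $x$ of $X_\xi$ satisfy
$d_T(v,x)\geq\gamma^2/3$.
\item{\rm (iii)} Fewer than $N/12$ edges $\{x,y\}$ of $X_\xi$ satisfy
$d_T(x,y)\geq\gamma$.
\end{description}
The graph $X_\xi$ is regular and has at least $3N$ edges. By (ii), at least
three quarters of them, hence at least $9N/4$, have an end $x$ with
$d_T(v,x)<\gamma^2/3$. Fewer than $N$ edges of $X_\xi$ have one of their
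parallel copies in $T$. So by (iii) there is an edge $\{x,y\}$ of $X_\xi$,
with no copy in $T$, such that $d_T(v,x)<\gamma^2/3$ and
$d_T(x,y)<\gamma$.

The path of $T$ from $x$ to $y$ has only edges of weight $1$. Thus its
vertices are vertices of $X_\xi$ or hubs of $\xi$. If it had no hub, it
would form with $\{x,y\}$ a cycle of $X_\xi$ of length at most $\gamma$,
which is impossible. So $d_T(x,h_{\xi,a})<\gamma$ for some $a$. Since
$\gamma\geq3$, it follows from (i) that
$$
d_T(v,z_{e_a})<\gamma^2/3+\gamma+\gamma^2/12<\gamma^2 .
$$
\QED

\medskip

We can now prove the hardness result for spanning trees.

\begin{Theorem}\label{stretch}
There is $c_0>0$ such that, given a weighted graph $G$ with weights written
in unary and an integer $K$, it is {\rm NP}-hard to distinguish between
$$
w(G)+\sigma(G)\leq K\qquad\mbox{and}\qquad\sigma(G)>c_0K\log w(G).
$$
\end{Theorem}

\demo Given a 3CNF-5 formula with $m$ clauses, construct $G$ as above and
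set $K=\lceil C\rceil\gamma^2N|V(H)|$. This takes polynomial time, and
$w(G)$ is bounded by a polynomial in $m$. If the formula is satisfiable,
then $w(G)+\sigma(G)\leq K$ by Proposition~\ref{girth}(a) and
Lemma~\ref{yes}.

Assume that the formula is far from satisfiable, and let $T$ be a spanning
tree. Let $U$ be the set of vertices $v$ of $H$ such that
$\sigma_\xi<\gamma^3N/12$ for every cell $\xi$ at $v$. For each $v\in U$
there is a label $a(v)$ such that $\{v,z_e\}$ is short for all
$e\in E(v,a(v))$. Indeed, otherwise we could choose $e_a\in E(v,a)$ with
$\{v,z_{e_a}\}$ not short for $a=1,2,3$, and the cell $(v;e_1,e_2,e_3)$
would contradict Lemma~\ref{cell}.

For this labeling of $U$, both halves of an active edge are short. By
Lemma~\ref{forest} the active edges form a forest in $H$, so there are
fewer than $|V(H)|$ of them. By Proposition~\ref{girth}(b), more than
$\delta|V(H)|$ vertices of $H$ are outside $U$. Different cells have no
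edge in common, and therefore
$$
\sigma(T)>\frac{\delta}{12}\,\gamma^3N|V(H)|
=\frac{\delta}{12\lceil C\rceil}\,\gamma K .
$$
As $\gamma\geq\delta\log m$ and $\log w(G)=O(\log m)$, the result follows
from Theorem~\ref{pcp}. \QED

\section{Totally unimodular bases}\label{unimodular}

The {\it order\/} of a partition $(P,Q)$ of the ground set of a matroid
with rank function $\rho$ is $\rho(P)+\rho(Q)-\rho(P\cup Q)$. It does not
change on passing to the dual matroid. We denote the cycle matroid of a
graph $G$ by $M(G)$. The following facts are classical. Part (a) is the
internally $4$-connected case of Seymour's decomposition theorem
\cite{seymour}, part (b) is in \cite[Section~8.6]{oxley}, and parts (c) and
(d) are theorems of Whitney \cite[Chapter~5]{oxley}.

\begin{Theorem}\label{matroids}
\begin{description}
\item{\rm (a)} Let ${\cal M}$ be a regular matroid in which every partition
of order $j\leq2$ has a part with at most $2^j-1$ elements. Then ${\cal M}$
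is graphic, cographic, or the ten-element matroid $R_{10}$.
\item{\rm (b)} If $G$ is $4$-connected, every partition of order $j\leq2$
of $M(G)$ has a part of rank at most $j$.
\item{\rm (c)} The dual $M(G)^*$ is graphic if and only if $G$ is planar.
\item{\rm (d)} If $G$ is simple and $3$-connected, then any graph without
isolated vertices, on the same edge set and with the same cycle matroid,
is $G$ up to the names of the vertices.
\end{description}
\end{Theorem}

\begin{Proposition}\label{split}
Let $G$ be a simple $4$-connected graph without triangles, with edge set
$E$, and let ${\cal B}$ be a totally unimodular basis of $G$. Then there is
a graph $G'$ with edge set $E\sqcup{\cal B}$ such that\/{\rm :}
\begin{description}
\item{\rm (a)} $E$ is the edge set of a spanning tree $T$ of $G'$.
\item{\rm (b)} Contracting the edges in ${\cal B}$ turns $G'$ into $G$.
\item{\rm (c)} For each $b\in{\cal B}$, the path of $T$ between the ends of
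$b$ consists of the edges of the cycle $b$.
\end{description}
\end{Proposition}

\demo Let $A$ be the matrix whose rows are the vectors of ${\cal B}$, and
let ${\cal M}$ be the vector matroid of $[\,I\,|\,A\,]$, on the ground set
${\cal B}\sqcup E$. It is regular of rank $\nu$. The rows of $A$ span the
kernel of the incidence matrix of $G$, so the restriction of ${\cal M}$ to
$E$ is $M(G)^*$. This restriction has rank $\nu$, and it is simple because
$G$ has no edge cut of size at most $2$. Delete the elements of ${\cal B}$
that are parallel to elements of $E$. We get a simple regular matroid
${\cal M}_0$ of rank $\nu$ that contains $E$.

Let $(P,Q)$ be a partition of ${\cal M}_0$ of order $j\leq2$. Since $E$
spans ${\cal M}_0$, the partition $(P\cap E,Q\cap E)$ has order at most $j$
in $M(G)^*$, and hence in $M(G)$. By Theorem~\ref{matroids}(b) we may
assume that $P\cap E$ has rank at most $2$ in $M(G)$. All the cycles of $G$
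have length at least $4$, so $P\cap E$ is independent in $M(G)$. Its
complement $Q\cap E$ therefore spans $M(G)^*$. Thus $Q$ has rank $\nu$ and
$P$ has rank $j$. As ${\cal M}_0$ is simple and binary, $|P|\leq2^j-1$.

Hence Theorem~\ref{matroids}(a) applies to ${\cal M}_0$. The graph $G$ has
minimum degree at least $4$ and no triangles. So it has at least $16$
edges, and it is not planar by Euler's formula. Consequently ${\cal M}_0$
is not $R_{10}$, and it is not graphic by Theorem~\ref{matroids}(c). Then
${\cal M}_0$ is cographic, and so is its parallel extension ${\cal M}$.

Write ${\cal M}^*=M(G')$ with $G'$ connected. Since ${\cal B}$ is a basis
of ${\cal M}$, the set $E$ is a basis of ${\cal M}^*$, which is (a). We have
$M(G'/{\cal B})=({\cal M}\setminus{\cal B})^*=M(G)$, so (b) follows from
Theorem~\ref{matroids}(d). The fundamental circuit of $b$ in ${\cal M}^*$
with respect to $E$ is the support of row $b$ of $[\,I\,|\,A\,]$, which is
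(c). \QED

\medskip

Keep this notation, and let $\pi\colon V(T)\rightarrow V(G)$ be the map
given by the contraction. The two {\it sides\/} of an edge $f$ of $T$ are
the components of $T\setminus\{f\}$. Let $S_f$ be the set of vertices of
$G$ that have preimages under $\pi$ on both sides of $f$.

\begin{Lemma}\label{bags}
{\rm (a)} The edge $f$ lies in at least $|S_f|$ cycles of ${\cal B}$.
{\rm (b)} If a connected subgraph of $G$ avoids $f$ and $S_f$, then all the
preimages of its vertices are on the same side of $f$.
\end{Lemma}

\demo (a) For $x\in S_f$, the set $\pi^{-1}(x)$ is connected by edges of
${\cal B}$, so one of these edges joins the two sides of $f$. By
Proposition~\ref{split}(c) the corresponding cycle contains $f$. Different
vertices $x$ give different cycles.

(b) A vertex outside $S_f$ has all its preimages on one side, and an edge
other than $f$ has both its ends in $T$ on one side. \QED

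\subsection*{Replacing vertices by tori}

Let $G$ be any weighted graph with $q$ edges, and let $G_4$ be obtained by
replacing each edge by four parallel edges of the same weight. Set
$Z=q\,w(G)$, so that $\sigma(G)\leq Z$. For each vertex $v$ of $G$ take a
copy $U_v$ of the Cartesian product of two cycles of length $4qZ$, with
vertex set $(\mathbb{Z}/4qZ\,\mathbb{Z})^2$. We call $U_v$ a {\it torus}.
It is $4$-connected and has no triangles. The vertices $(jZ,jZ)$,
$0\leq j<4q$, are its {\it ports}. Different ports lie in different rows,
and a path of $U_v$ between two different ports meets at least $Z$ rows.

The graph $G^+$ is the disjoint union of the tori together with the
following edges, called {\it links}. For each edge $\{u,v\}$ of $G_4$ we
join a port of $U_u$ to a port of $U_v$, using each port at most once. We
identify the links with the edges of $G_4$. Set $M=|V(G^+)|\,|E(G^+)|$. The
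edges of the tori get weight $1$ in $G^+$, and a link $e$ gets weight
$Mw(e)$.

The links form a matching, so $G^+$ is simple, has no triangles, and has
maximum degree at most $5$. It is $4$-connected: after three vertices are
deleted, each torus is still connected and each edge of $G$ still has one
of its four links.

\begin{Theorem}\label{transfer}
For every weighted graph $G$,
$$
M\sigma(G)\ \leq\ {\rm tu}(G^+)\ \leq\ {\rm fb}(G^+)\ \leq\
5M\,(w(G)+\sigma(G)).
$$
\end{Theorem}

\demo Let $R$ be a spanning tree of $G$ with $\sigma(R)=\sigma(G)$. Take a
spanning tree in each torus and one link for each edge of $R$. This is a
spanning tree of $G^+$. In its fundamental cycles the edges of the tori
have total weight at most $M$, and the links have total weight at most
$4M(w(G)+\sigma(R))$. This proves the last inequality.

For the first one, let ${\cal B}$ be a totally unimodular basis of $G^+$,
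and write its length as $M\beta$. We must show that $\sigma(G)\leq\beta$.
Let $T$, $\pi$ and $S_f$ be given by Proposition~\ref{split} for $G^+$.
Each link lies on a cycle, hence on a cycle of ${\cal B}$. From this and
Lemma~\ref{bags}(a) we get
\begin{equation}\label{beta}
4w(G)\leq\beta,\qquad\sum_{f}w(f)\,|S_f|\leq\beta,
\end{equation}
where, here and below, $f$ runs over the links. If $|S_f|\geq Z$ for some
link $f$, then $\beta\geq Z\geq\sigma(G)$ and we are done. So assume that
$|S_f|<Z$ for every link $f$.

Let $\overline T$ be the tree obtained from $T$ by contracting all the
edges of the tori. Its edges are the links, which we measure with their
weights $w$ in $G_4$; let $d$ be the resulting distance. A node of
$\overline T$ is a subtree of $T$ that $\pi$ maps into a single torus
$U_v$, and we say that the node {\it lies over\/} $v$. If $e$ is an edge of
$G_4$ at $v$, let $n(e,v)$ be the end of $e$ in $\overline T$ that lies
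over $v$.

Fix $v$ and a link $f$. Call a row or a column of $U_v$ {\it clean\/} if it
avoids $S_f$. There are clean rows and clean columns, and their union is
connected. By Lemma~\ref{bags}(b) all the preimages of this union are on
one side of $f$, which we call the {\it main side\/} for $v$. We make two
observations.
\begin{description}
\item{\rm (i)} A node over $v$ that is not a leaf of $\overline T$ is on the
main side of $f$. Indeed, its image is connected and contains two
different ports. So it meets at least $Z$ rows, and one of them is clean.
\item{\rm (ii)} There are at most $|S_f\cap U_v|$ edges $e$ at $v$ such that
$n(e,v)$ is not on the main side of $f$. Indeed, the ports of these edges
lie in different rows, and none of these rows is clean.
\end{description}

We claim that there is a node $h(v)$ over $v$ such that all the other nodes
over $v$ are leaves, and
\begin{equation}\label{home}
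\sum_{e\ni v}d(n(e,v),h(v))\ \leq\ 2\sum_fw(f)\,|S_f\cap U_v| .
\end{equation}
Two different nodes are separated by some link. So by (i) at most one node
over $v$ is not a leaf. If there is such a node, take it as $h(v)$. It is
on the main side of every link, and (\ref{home}) follows from (ii), even
without the factor $2$. If there is none, let $a_f$ and $b_f$ be the
numbers of edges $e$ at $v$ with $n(e,v)$ on each of the two sides of $f$.
When $h(v)$ is chosen uniformly among the nodes $n(e,v)$, the average of
the left side of (\ref{home}) is
$$
\sum_fw(f)\,\frac{2a_fb_f}{a_f+b_f}\ \leq\ 2\sum_fw(f)\min\{a_f,b_f\}.
$$
By (ii), some choice satisfies (\ref{home}). This proves the claim.

The tree $\overline T$ has at least four edges, and the nodes $h(v)$
include all its nodes that are not leaves. Hence they induce a subtree of
$\overline T$, with exactly one node over each vertex of $G$. Its edges
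therefore form a spanning tree $R$ of $G_4$, which we also regard as a
spanning tree of $G$, and $d_R(u,v)=d(h(u),h(v))$. For each edge
$e=\{u,v\}$ of $G_4$ we have
$$
d_R(u,v)\leq d(h(u),n(e,u))+w(e)+d(n(e,v),h(v)).
$$
Summing over $e$ and using (\ref{home}) and (\ref{beta}), we obtain
$$
4\sigma(G)\ \leq\ 4w(G)+2\sum_fw(f)\,|S_f|\ \leq\ 3\beta .
$$
Thus $\sigma(G)\leq\beta$, as required. \QED

\section{Short cycle bases}\label{bases}

For a weighted graph $G$, let $\widehat G$ be the unweighted graph obtained
from $G^+$ by replacing each edge of weight $k$ by a path with $k$ edges.
It is simple and $2$-connected, and has maximum degree at most $5$. Its
size is bounded by a polynomial in $w(G)$. The cycles of $\widehat G$
correspond to those of $G^+$ and have the same lengths. The matrix of a
basis changes only by repetition of columns, up to sign, and fundamental
bases correspond to fundamental bases. Hence ${\rm cb}$, ${\rm tu}$ and
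${\rm fb}$ take the same values on $\widehat G$ and on $G^+$.

\begin{Theorem}\label{main}
There is a constant $c>0$ with the following property. Given an integer $L$
and an unweighted simple $2$-connected graph with $n$ vertices and maximum
degree at most $5$, it is {\rm NP}-hard to distinguish between the
following cases\/{\rm :}
\begin{description}
\item{\rm (a)} The graph has a fundamental basis of length at most $L$.
\item{\rm (b)} Every totally unimodular basis of the graph has length
greater than $cL\log n$.
\end{description}
\end{Theorem}

\demo Let $(G,K)$ be an instance of the problem in Theorem~\ref{stretch}.
Construct $\widehat G$ and set $L=5MK$; this takes polynomial time. We apply
Theorem~\ref{transfer}. If $w(G)+\sigma(G)\leq K$, then
${\rm fb}(\widehat G)\leq L$. If $\sigma(G)>c_0K\log w(G)$, then
${\rm tu}(\widehat G)>(c_0/5)L\log w(G)$. It remains to observe that
$\log n=O(\log w(G))$ for $n=|V(\widehat G)|$. \QED

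\medskip

The factor $\log n$ cannot be improved by much, because of the next result.

\begin{Theorem}{\rm\cite{AN}}\label{petal}
In an unweighted connected graph with $n$ vertices and $q$ edges one can
find, in polynomial time, a spanning tree of total stretch
$O(q\log n\log\log n)$.
\end{Theorem}

\begin{Corollary}
For unweighted graphs, ${\rm fb}(G)$ and ${\rm tu}(G)$ can be approximated
within $O(\log n\log\log n)$ in polynomial time. Unless ${\rm P}={\rm NP}$,
neither can be approximated within $c\log n$ in polynomial time.
\end{Corollary}

\demo The second assertion follows from Theorem~\ref{main} and
${\rm tu}(G)\leq{\rm fb}(G)$. For the first, delete the bridges and treat
each component separately. Then each edge lies on a cycle of any basis, so
${\rm tu}(G)\geq q$. The fundamental basis of a spanning tree $T$ has
length
\begin{equation}\label{length}
\sum_{e\notin T}(1+d_T(e))=\sigma(T)+q-2(n-1)\leq\sigma(T)+q,
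\end{equation}
and we apply Theorem~\ref{petal}. \QED

\medskip

In the {\it optimum communication spanning tree\/} problem of Hu \cite{hu}
one is given a graph with edge lengths and a requirement $r(x,y)\geq0$ for
each pair of vertices. One looks for a spanning tree $T$ that minimizes
$\sum r(x,y)\,d_T(x,y)$.

\begin{Corollary}
Unless ${\rm P}={\rm NP}$, neither the minimum average stretch of a spanning
tree nor the cost of an optimum communication spanning tree can be
approximated within $(c/4)\log n$ in polynomial time. This holds for
unweighted graphs of maximum degree at most $5$.
\end{Corollary}

\demo Let $T$ be a spanning tree of an unweighted $2$-connected graph. Both
$\sigma(T)$ and the length of the fundamental basis of $T$ are at least
$q$, and by (\ref{length}) they differ by at most $q$. So they are within a
factor $2$ of each other, and Theorem~\ref{main} applies. The total stretch
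is the communication cost for the requirements that are $1$ on adjacent
pairs and $0$ on the others. \QED

\medskip

Theorem~\ref{transfer} also gives a separation that does not depend on any
complexity assumption.

\begin{Corollary}
There are arbitrarily large unweighted graphs of maximum degree at most $5$
for which ${\rm tu}/{\rm cb}=\Omega(\log n)$.
\end{Corollary}

\demo Let $G$ be the $k\times k$ grid with unit weights. By \cite{AKPW} we
have $\sigma(G)=\Omega(k^2\log k)$, so
${\rm tu}(G^+)=\Omega(Mk^2\log k)$. The squares of $G$, together with three
cycles of length $2$ for each edge of $G$, give a basis of $G_4$ of length
at most $16k^2$. Extend each of these cycles to a cycle of $G^+$ by paths
inside the tori, and add a fundamental basis of each torus. A linear
relation among these cycles restricts on the links to a relation in $G_4$.
So it involves only cycles of the tori, and it is trivial. The number of
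cycles is the cycle rank of $G^+$, and hence
${\rm cb}(G^+)\leq16Mk^2+M$. Since $\widehat G$ has size polynomial in $k$,
it has the required property. \QED

\medskip

We do not know whether the remaining factor $\log\log n$ can be removed. By
(\ref{length}), it would suffice to find spanning trees of average stretch
$O(\log n)$ in polynomial time; the existence of such trees was conjectured
in \cite{AKPW}.

\end{document}
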